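\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\title[Classification of local limit theorems]{The classification of local limit theorems on relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand\Z{\mathbb{Z}}
\newcommand\HH{\mathcal{H}}
\newcommand\Gb{\overline{\Gamma}}
\newcommand\Fl{\mathrm{Fl}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the local limit theorem of every symmetric, finitely supported and admissible random walk on a non-elementary group which is hyperbolic relative to virtually nilpotent subgroups. After normalization by the spectral radius, the return probability behaves like $n^{-3/2}$, $n^{-5/3}$, $n^{-3/2}\log(n)^{-1/2}$ or $n^{-d/2}$, where $d\geq5$ is the growth degree of a parabolic subgroup. For each such group, we find exactly which of these laws occur. For arbitrary parabolic subgroups, we prove the $n^{-3/2}$ law for spectrally positive recurrent random walks, as conjectured by Dussaule, Peign\'e and Tapie.
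\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma$ be a finitely generated group and let $\mu$ be a probability measure on $\Gamma$. Throughout, $\mu$ is symmetric, finitely supported and \emph{admissible}, meaning that its support generates $\Gamma$. To avoid parity cases, we also take $\mu$ aperiodic. We write $\rho=\limsup\mu^{*n}(e)^{1/n}$ for the spectral radius, $R=1/\rho$, and
$$G(x,y|r)=\sum_{n\geq0}\mu^{*n}(x^{-1}y)r^n$$
for the Green function. A local limit theorem is an asymptotic equivalent of $\mu^{*n}(x)$ as $n\to\infty$.

On a non-elementary hyperbolic group, one always has $\mu^{*n}(x)\sim C_xR^{-n}n^{-3/2}$. This is due to Gou\"ezel \cite{Go}, following his work with Lalley \cite{GL}. On free products of lattices, Cartwright \cite{Ca} found the exponents $d/2$, $d\geq5$, and Candellero and Gilch \cite{CG} described the transitions between these exponents. Dussaule, Peign\'e and Tapie \cite{DPTex} then discovered two further laws: $n^{-5/3}$ on $\Z^3*\Z^5$ and $n^{-3/2}\log(n)^{-1/2}$ on $\Z^3*\Z^6$. They arise for a critical convex combination of measures on the two factors. These authors proposed to complete the classification, for free products and for relatively hyperbolic groups. We carry this out here.

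\medskip
From now on, $\Gamma$ is non-elementary and hyperbolic relative to a finite family $\HH$ of infinite subgroups, which represent the conjugacy classes of maximal parabolic subgroups. Since $\Gamma$ is non-amenable, $G(e,e|R)$ is finite \cite[Theorem~7.8]{Wo}. We use the terminology of \cite{DG,D1}. The measure $\mu$ is
\begin{itemize}
\item \emph{convergent} if $\frac{d}{dr}G(e,e|r)$ is finite at $R$, and \emph{divergent} otherwise;
\item \emph{spectrally degenerate along} $H\in\HH$ if the first return kernel of $R\mu$ to $H$ has spectral radius $1$;
\item \emph{spectrally positive recurrent} if it is divergent and, for every $H\in\HH$,
$$\sum_{h,h'\in H}G(e,h|R)G(h,h'|R)G(h',e|R)<\infty.$$
\end{itemize}

The following was known. If $\mu$ is degenerate along no $H$, then it is divergent \cite[Proposition~5.8]{D1} and the $n^{-3/2}$ law holds \cite{D2}. If $\mu$ is spectrally positive recurrent, then $\mu^{*n}(e)\asymp R^{-n}n^{-3/2}$ \cite{D1}, and a true asymptotic is conjectured in \cite{DPT}. If $\mu$ is convergent and the parabolic subgroups are virtually abelian, an $n^{-d/2}$ law holds \cite{DPT}; the nilpotent case is left open there. In the divergent degenerate case, precise asymptotics were available only on free products.

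Our first result proves the conjecture, with no assumption on $\HH$.

\begin{theorem}\label{thmSPR}
If $\mu$ is spectrally positive recurrent, then for every $x\in\Gamma$ there is $C_x>0$ such that $\mu^{*n}(x)\sim C_xR^{-n}n^{-3/2}$.
\end{theorem}

Let $d_H$ be the degree of polynomial growth of $H$ if $H$ is virtually nilpotent, and let $d_H=\infty$ otherwise. Set
$$d=d(\mu)=\min\{d_H:\ \mu\text{ is spectrally degenerate along }H\},\qquad\min\emptyset=\infty.$$

\begin{theorem}\label{thmLLT}
Assume that every $H\in\HH$ along which $\mu$ is spectrally degenerate is amenable. Then $d\geq5$, and for every $x\in\Gamma$ there is $C_x>0$ such that
$$\mu^{*n}(x)\sim C_xR^{-n}\times\begin{cases}
n^{-d/2}&\text{if $\mu$ is convergent and $d<\infty$},\\
n^{-5/3}&\text{if $\mu$ is divergent and $d=5$},\\
n^{-3/2}\log(n)^{-1/2}&\text{if $\mu$ is divergent and $d=6$},\\
n^{-3/2}&\text{if $\mu$ is divergent and $7\leq d\leq\infty$}.
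\end{cases}$$
If $\mu$ is convergent and $d=\infty$, then $R^n\mu^{*n}(x)$ decays faster than every power of $n$.
\end{theorem}

A convergent measure is degenerate along some $H$. So if all parabolic subgroups are virtually nilpotent, the four displayed cases are exhaustive.

It remains to decide which cases occur on a given group. Dussaule and Gekhtman \cite{DG} suggested that degenerate measures should exist whenever there is a virtually abelian parabolic subgroup of large rank. We prove this with the optimal threshold, and we also produce the phase transition.

\begin{theorem}\label{thmconstruction}
Let $H\in\HH$ be virtually nilpotent with $d_H\geq5$. Then $\Gamma$ carries measures of each of the following kinds, none of them degenerate along a member of $\HH\setminus\{H\}$:
\begin{enumerate}
\item convergent and spectrally degenerate along $H$;
\item divergent and spectrally degenerate along $H$;
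\item not spectrally degenerate along $H$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Assume that every $H\in\HH$ is virtually nilpotent, and let $\mathcal D=\{d_H:H\in\HH\}$. As $\mu$ varies, the laws taken by $R^n\mu^{*n}(e)$ are exactly the following: $n^{-3/2}$; $n^{-d/2}$ for each $d\in\mathcal D$ with $d\geq5$; $n^{-5/3}$ if $5\in\mathcal D$; and $n^{-3/2}\log(n)^{-1/2}$ if $6\in\mathcal D$.
\end{corollary}

For example, on the fundamental group of a cusped real hyperbolic $6$-manifold of finite volume, the list is $n^{-3/2}$, $n^{-5/3}$, $n^{-5/2}$. In real dimension $7$, or in complex dimension $3$, it is $n^{-3/2}$, $n^{-3/2}\log(n)^{-1/2}$, $n^{-3}$. We do not treat non-symmetric measures, nor degeneracy along non-amenable subgroups beyond Theorem~\ref{thmSPR}.

\medskip
As in \cite{GL,Go,DPTex}, we establish asymptotic differential equations for the Green function and then apply Karamata's theorem. We obtain these equations without a free product formula and without the symbolic coding of \cite{D2,DPT}.

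Section~\ref{secparabolic} studies the first return kernels by comparing Dirichlet forms. In Section~\ref{secpolygons}, we write the derivatives of the Green function as sums over polygons modulo $\Gamma$. We evaluate these sums with a Patterson--Sullivan measure, in line with the analogy with \cite{DOP} stressed in \cite{D1,DPT}. Section~\ref{secLLT} proves Theorems~\ref{thmSPR} and~\ref{thmLLT}. Section~\ref{secconstruction} proves Theorem~\ref{thmconstruction}.

\section{Green functions along parabolic subgroups}\label{secparabolic}

\subsection{Notation}
Multiplying $\mu$ by a constant changes none of the notions above, and in Section~\ref{secconstruction} we will not normalize it. Let $|x|$ be the word length given by the support of $\mu$. Let $P$ be the convolution operator on $\ell^2(\Gamma)$, so that $\|P\|=\rho$.

Fix a small $t_0>0$. For $t\in[0,t_0]$, the \emph{weight} of a path $(x_0,\dots,x_n)$ is $(\rho+t)^{-n}\prod_i\mu(x_{i-1}^{-1}x_i)$. We work with
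$$G_t(x,y)=\sum_{n\geq0}(\rho+t)^{-n-1}\mu^{*n}(x^{-1}y),$$
which for $t>0$ is the kernel of $(\rho+t-P)^{-1}$. Let $G_t^k$ be its $k$th power and put $T_k(t)=G_t^k(e,e)$. Then $T_k'=-kT_{k+1}$, and $\mu$ is convergent if and only if $T_2(0)=\sum_xG_0(e,x)^2$ is finite.

Constants $c,C$ are positive, independent of $t$, and may change from line to line. Asymptotics in $t$ refer to $t\to0^+$. We have $G_t(x,y)\leq G_0(e,e)$ and
\begin{equation}\label{supermult}
G_t(x,y)G_t(y,z)\leq G_0(e,e)\,G_t(x,z).
\end{equation}
In particular, multiplying an argument of $G_t$ on the right by a fixed element changes $G_t$ by a bounded factor. We call this the Harnack inequality.

\subsection{Geometry and Ancona inequalities}
Let $X\supset\Gamma$ be the cusped space, obtained by gluing a horoball to the Cayley graph along each coset $\gamma H$, $H\in\HH$. It is proper and hyperbolic. Let $\partial\Gamma=\partial X$ and $\Gb=\Gamma\cup\partial\Gamma$. We say that $\gamma\in\Gamma$ \emph{$D$-separates} $x$ and $y$ if their Gromov product in $X$ satisfies $(x|y)_\gamma\leq D$. We use the following standard facts; see \cite{Bo,GM}.

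\smallskip
(G1) Each $H\in\HH$ fixes a point $\xi_H\in\partial\Gamma$ and acts properly and cocompactly on $\Gb\setminus\{\xi_H\}$. Fix a set $E=E_H\ni e$ of representatives of the cosets $Hx$ which is relatively compact in $\Gb\setminus\{\xi_H\}$. Define the projection $\pi$ to $H$ by $\pi(hy)=h$ for $h\in H$, $y\in E$, and define projections to the cosets $\gamma H$ by translation. Then $hE\to\xi_H$ uniformly as $h\to\infty$. Also, $\pi(x)^{-1}\pi(xs)$ stays in a finite set for $|s|\leq1$.

(G2) The approximate centre in $X$ of three points of $\Gamma$ is deep in the horoball of a coset if and only if their projections to that coset are pairwise far apart. The number of $\gamma$ that pairwise $D$-separate three given points is bounded in terms of $D$.

(G3) The action on $\partial\Gamma$ is minimal. Every boundary point is either one of the countably many parabolic points $\gamma\xi_H$, or conical. There is $D_0$ such that every geodesic ray to a conical point passes within $D_0$ of infinitely many points of $\Gamma$.

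\smallskip
Fix $L_0$ so large that two properties hold. First, for each $H$, the sets $E$ and $\bigcup_{|h|>L_0}hE$ have disjoint closures. Second, a triple has projections pairwise at distance $>L_0$ on at most one coset. Put
$$\theta_t(x,y)=\frac{G_t(x,y)}{G_t(x,e)G_t(e,y)}.$$
By \eqref{supermult}, $\theta_t\geq c$.

\begin{proposition}[Dussaule--Gekhtman]\label{Ancona}\leavevmode
\begin{enumerate}
\item[(a)] If $e$ $D$-separates $x$ and $y$, then $\theta_t(x,y)\leq C_D$.
\item[(b)] Let $\xi$ be conical, let $Z\subset\Gamma$ be a set whose closure does not contain $\xi$, and let $\epsilon>0$. There is a neighbourhood $U$ of $\xi$ such that $|\theta_t(x,z)/\theta_t(x',z)-1|\leq\epsilon$ for all $x,x'\in U\cap\Gamma$, all $z\in Z$ and all $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
These follow from the Floyd--Ancona inequalities up to the spectral radius \cite[Theorem~1.6]{DG}. Indeed, by \cite{Ge}, distinct points that are $D$-separated by $\gamma$ are at Floyd distance at least $c_D$ as seen from $\gamma$. The weak inequality is then (a). The strong inequality gives
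$$\left|\frac{G_t(x,z)G_t(x',z')}{G_t(x',z)G_t(x,z')}-1\right|\leq C_De^{-c_Dn}$$
whenever each of $n$ distinct points $D$-separates both $x,x'$ from both $z,z'$. For (b), take $z'=e$, and use (G3) to choose $n$ points far out along a ray to $\xi$.
\end{proof}

\subsection{First return kernels}
Fix $H\in\HH$; we drop it from the notation when possible. We regard functions on $H$ as convolution operators on $\ell^2(H)$, with operator norm $\|\cdot\|$ and trace $\tau(f)=f(e)$. We write $|f|_1$ for the $\ell^1$ norm and $\|f\|_k=\tau((f^*f)^{k/2})^{1/k}$. For $h\in H$ and $y\in\Gamma$, define:
\begin{itemize}
\item $g_t(h)=G_t(e,h)$;
\item $q_t(h)$, as $(\rho+t)$ times the total weight of the paths of positive length from $e$ to $h$ with no interior vertex in $H$;
\item $f_{y,t}(h)$, as the total weight of the paths from $y$ that first meet $H$ at their endpoint $h$; and $\psi_t(y)=|f_{y,t}|_1$.
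\end{itemize}
Cutting paths at their visits to $H$ gives
\begin{equation}\label{firstreturn}
g_t=\sum_{n\geq0}(\rho+t)^{-n-1}q_t^{*n},\qquad G_t(y,h)=(f_{y,t}*g_t)(h).
\end{equation}
Since $g_0(e)<\infty$, we have $\|q_t\|\leq\|q_0\|\leq\rho$. Degeneracy along $H$ means that $\|q_0\|=\rho$. If it fails, then $\|g_t\|$ and all the $\tau(g_t^k)$ are bounded. The sum in the definition of spectral positive recurrence is a multiple of $\tau(g_0^3)=\lim\tau(g_t^3)$.

By (G1) and Proposition~\ref{Ancona}(a), uniformly in $y,y'\in E$,
\begin{equation}\label{factor}
\begin{aligned}
G_t(y,h)&\asymp G_t(y,e)\,g_t(h)&&(h\in H),\\
G_t(y,hy')&\asymp G_t(y,e)\,g_t(h)\,G_t(e,y')&&(h\in H,\ |h|>L_0).
\end{aligned}
\end{equation}

\begin{lemma}[{\cite[Proposition~6.3]{DG}}]\label{L2}
We have $\sum_hg_0(h)^2<\infty$. Consequently $\sum_{y\in E}G_t(e,y)^2\asymp T_2(t)$.
\end{lemma}

\begin{proof}
Choose $\gamma$ with $\gamma\xi_H\neq\xi_H$, and a neighbourhood $V$ of $\xi_H$ such that $\gamma V$ is relatively compact in $\Gb\setminus\{\xi_H\}$. For $h$ outside a finite set $F$, the sets $h\gamma V$ lie in $V$ and have bounded overlap. For $t>0$, the finite positive number $M=\sum_{y\in V\cap\Gamma}G_t(e,y)^2$ thus satisfies $M\geq cM\sum_{h\notin F}g_t(h)^2$, by \eqref{supermult}. Let $t\to0$. The second claim follows from \eqref{factor}.
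\end{proof}

For the rest of this section, $H$ is amenable, so that $|q_t|_1=\|q_t\|$ by Kesten's theorem. For a finite symmetric measure $m$ on $H$, let $\Delta^m=|m|_1\delta_e-m$. This operator is non-negative and increases with $m$. Put
$$\Delta_t=\Delta^{q_t},\qquad\kappa(t)=\rho+t-|q_t|_1,\qquad b(t)=\sum_{y\in E}\psi_t(y)^2.$$
Then $\kappa(t)\geq t$, and degeneracy along $H$ means that $\kappa(0)=0$. For $t>0$, we have $g_t=(\kappa(t)+\Delta_t)^{-1}$ and $|g_t|_1=1/\kappa(t)$.

\begin{lemma}\label{kappa}
We have $\psi_t(y)\asymp G_t(y,e)$ for $y\in E$, and $\kappa'(t)=b(t)\asymp T_2(t)$ for $t>0$.
\end{lemma}

\begin{proof}
By \eqref{firstreturn}, $\psi_t(y)=\kappa(t)\sum_hG_t(y,h)$ for $t>0$. That is,
\begin{equation}\label{average}
\varphi_t(y):=\frac{\psi_t(y)}{G_t(y,e)}=\sum_{h\in H}\kappa(t)g_t(h)\,\theta_t(y,h).
\end{equation}
This is an average of the $\theta_t(y,h)$, so the first claim follows from \eqref{factor}. It extends to $t=0$ by monotone convergence. Lemma~\ref{L2} then gives $b\asymp T_2$.

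Differentiating $|q_t|_1$ term by term amounts to marking an interior vertex $x$ of a first return path. As $\mu$ is symmetric and $\psi_t$ is $H$-invariant,
\[-\frac{d}{dt}|q_t|_1=\sum_{x\notin H}f_{x,t}(e)\psi_t(x)=\sum_{y\in E\setminus\{e\}}\psi_t(y)^2=b(t)-1.\qedhere\]
\end{proof}

The group $H$ is finitely generated. Let $|\cdot|_H$ be a word length on it. The next lemma is a variant of a moment bound for thickened parabolic subgroups in \cite{DG}.

\begin{lemma}\label{moment}
We have $\sum_{|h|_H>n}q_0(h)\leq Ce^{-cn}$.
\end{lemma}

\begin{proof}
The kernel $\mu(x^{-1}y)\psi_0(y)/(\rho\psi_0(x))$ is $H$-invariant. Its row sums are $1$ off $H$ and $|q_0|_1/\rho\leq1$ on $H$. Consider the corresponding, possibly killed, Markov chain. Its first return to $H$ from $e$ has law $q_0/\rho$. Started at $x$, it visits $e$ with probability
$$\frac{G_0(x,e)}{G_0(e,e)\psi_0(x)}\asymp g_0(\pi(x)),$$
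by \eqref{factor} and Lemma~\ref{kappa}. By Lemma~\ref{L2}, there are $p>0$ and $M$ such that this probability is at least $2p$ on $E$, and at most $p$ when $|\pi(x)|_H>M$.

So from any $x$, with probability at least $p$, the chain hits $H$ before its projection has moved by more than $M$. The projection has bounded increments, and the strong Markov property concludes the proof.
\end{proof}

Let $\Lambda_{k,d}(s)$ be $s^{d/2-k}$ if $k>d/2$, $\log(1/s)$ if $k=d/2$, and $1$ if $k<d/2$.

\begin{lemma}\label{traces}
If $\mu$ is spectrally degenerate along the amenable group $H$, then $\tau(g_t^k)\sim c_k\Lambda_{k,d_H}(\kappa(t))$ for every $k\geq1$. In particular, $d_H\geq5$.
\end{lemma}

\begin{proof}
Let $m$ be symmetric with finite support generating $H$. Then $\Delta^m$ is a multiple of $\delta_e-m'$ for a lazy probability measure $m'$. If $d_H<\infty$, Alexopoulos' theorem \cite[Corollary~1.17]{Al} gives $m'^{*n}(e)\sim cn^{-d_H/2}$. By Karamata's theorem, the spectral measure of $\Delta^m$ gives $[0,s]$ a mass $\sim cs^{d_H/2}$. Hence, for $a>0$ and $k\geq d_H/2$,
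\begin{equation}\label{finiterange}
\tau\big((s+a\Delta^m)^{-k}\big)\sim c_{m,k}\,a^{-d_H/2}\Lambda_{k,d_H}(s),\qquad s\to0.
\end{equation}
For $k<d_H/2$, the left side is bounded. This remains true if $d_H=\infty$, since $m'^{*n}(e)$ then decays faster than every power by the theorems of Gromov and Varopoulos \cite[\S\S3, 14]{Wo}.

We now compare Dirichlet forms, as in \cite{PS}. For a fixed $m$ as above, we have $2\delta_e-\delta_h-\delta_{h^{-1}}\leq C|h|_H^2\Delta^m$. Let $\epsilon\in(0,1)$, and take for $m$ the restriction of $q_0$ to a large ball. By Lemma~\ref{moment} and the pointwise convergence $q_t\uparrow q_0$, for small $t$,
$$(1-\epsilon)\Delta^m\leq\Delta_t\leq\Delta_0\leq(1+\epsilon)\Delta^m.$$
By the min-max principle, $0<A\leq B$ implies $\tau(B^{-k})\leq\tau(A^{-k})$.

For $k<d_H/2$, the monotone function $\tau(g_t^k)$ is therefore bounded. For $k\geq d_H/2$, \eqref{finiterange} shows that the upper and lower limits of $\tau(g_t^k)/\Lambda_{k,d_H}(\kappa(t))$ are positive and finite, with ratio at most $(\frac{1+\epsilon}{1-\epsilon})^{d_H/2}$. So they are equal. Finally, $\tau(g_t^2)$ is bounded by Lemma~\ref{L2}, which forces $2<d_H/2$.
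\end{proof}

\section{Sums over polygons}\label{secpolygons}

\subsection{Rough estimates}
For $k\geq3$, $v\in\Gamma$ and $\mathbf x\in\Gamma^k$, let
$$W_t^v(\mathbf x)=G_t(x_1,x_2)\cdots G_t(x_{k-1},x_k)\,G_t(x_k,x_1v).$$
Then $G_t^k(e,v)$ is the sum of $W_t^v$ over $\Gamma\backslash\Gamma^k$. Let $Z_{H,k}^v(t)$ be the sum of $W_t^v$ over the $H$-orbits of tuples whose projections to $H$ are pairwise at distance $>L_0$. The next two statements are closely related to the estimates of \cite{D1}.

\begin{proposition}\label{polygons}
For fixed $k\geq3$ and $v$,
$$G_t^k(e,v)=\sum_{H\in\HH}Z_{H,k}^v(t)+O\big(T_{k-1}(t)^k\big),\qquad Z^v_{H,k}(t)\leq CT_2(t)^k\,\tau(g_{H,t}^k).$$
\end{proposition}

\begin{proof}
The second bound follows from \eqref{factor} and the Harnack inequality. For the first, we claim that there is $D$ such that every $\mathbf x\in\Gamma^k$ satisfies one of the following.
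\begin{enumerate}
\item[(i)] Its projections to some coset are pairwise at distance $>L_0$.
\item[(ii)] There are $\gamma\in\Gamma$ and a partition of the indices into classes of size at most $k-2$, such that $\gamma$ $D$-separates points of different classes.
\end{enumerate}
It suffices to show that every sequence of tuples has a subsequence satisfying (i), or (ii) with a fixed $D$. We pass to subsequences freely.

Suppose first that the centre of $(x_1,x_2,x_3)$ stays at bounded distance from $\Gamma$. Translate it so that it stays bounded. Declare $i\sim j$ if $i=j$ or $(x_i|x_j)_e\to\infty$. By hyperbolicity this is an equivalence relation, and $1,2,3$ lie in different classes. So (ii) holds with $\gamma=e$.

Otherwise, by (G2), the projections of $x_1,x_2,x_3$ to some coset move away from each other. Declare $i\sim j$ if the projections of $x_i$ and $x_j$ stay at bounded distance. There are again at least three classes. If all are singletons, then (i) holds. If not, take a class $A$ with $2\leq|A|\leq k-2$, and let $\gamma$ be the projection of one of its points. By (G1), (ii) holds for the partition $\{A,A^c\}$. This proves the claim.

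The coset in (i) is unique, so the tuples satisfying (i) contribute exactly $\sum_HZ^v_{H,k}$. For the other tuples, replace $v$ by $e$ using the Harnack inequality, and translate so that $\gamma=e$. Whenever two cyclically consecutive indices $i,j$ lie in different classes, bound $G_t(x_i,x_j)$ by $CG_t(x_i,e)G_t(e,x_j)$.

The sum then factors over the maximal runs of cyclically consecutive indices in one class. A run of length $l\leq k-2$ contributes $T_{l+1}\leq CT_{k-1}$. There are at most $k$ runs, and $T_{k-1}\geq c$.
\end{proof}

For $t>0$, consider the probability measure on $\Gb$
$$\nu_t=\frac1{T_2(t)}\sum_{x\in\Gamma}G_t(e,x)^2\delta_x.$$
Measures of this kind are studied by thermodynamic formalism in \cite{GL,Go,D2}. Setting $K_t(\gamma,x)=G_t(\gamma,x)/G_t(e,x)$, we have
\begin{equation}\label{conformal}
\gamma_*\nu_t=K_t(\gamma,\cdot)^2\nu_t\asymp\nu_t\qquad\text{for each fixed }\gamma.
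\end{equation}

\begin{lemma}\label{lower}
We have $T_3\geq cT_2^3$.
\end{lemma}

\begin{proof}
Take three open sets $U_i\subset\Gb$ that meet $\partial\Gamma$ and have disjoint closures. By minimality, finitely many translates of $U_i$ cover $\Gb$. Hence $\nu_t(U_i)\geq c$ by \eqref{conformal}. By (G2), a $\Gamma$-orbit of triples meets $U_1\times U_2\times U_3$ a bounded number of times. Finally, $W_t^e(\mathbf x)\geq c\prod_iG_t(e,x_i)^2$.
\end{proof}

\subsection{A Patterson--Sullivan measure}
In this subsection, $\mu$ is divergent. Then every limit point $\nu$ of $\nu_t$ is carried by $\partial\Gamma$. By \eqref{factor}, $\nu_t(hE)\leq Cg_0(h)^2$, and this is summable over $h\in H$. Thus $\nu(\{\xi_H\})=0$. By \eqref{conformal}, no parabolic point is an atom, so $\nu$ is carried by the conical points.

We will use the following form of the continuous mapping theorem.

\smallskip
$(*)$ Let $F_t$ be uniformly bounded functions on $\Gamma^k$ that converge pointwise as $t\to0$. Assume that, at each tuple $\boldsymbol\xi$ of conical points, their oscillation on small neighbourhoods of $\boldsymbol\xi$ is small uniformly in $t$. We then call them \emph{equicontinuous}. In this case $F_t(\mathbf y)$ has a limit $F(\boldsymbol\xi)$ as $(t,\mathbf y)\to(0,\boldsymbol\xi)$, and $\int F_t\,d\nu_t^{\otimes k}\to\int F\,d\nu^{\otimes k}$ along any sequence for which $\nu_t\to\nu$.

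\smallskip
By Proposition~\ref{Ancona}(b), this applies to $K_t(\gamma,\cdot)=G_t(\gamma,e)\theta_t(\gamma,\cdot)$. Its limit $K(\gamma,\xi)$ is positive and does not depend on $\nu$. Passing to the limit in \eqref{conformal}, we see that $\nu$ is \emph{conformal}: it is a probability measure on the conical points with $\gamma_*\nu=K(\gamma,\cdot)^2\nu$ for all $\gamma$.

\begin{proposition}\label{unique}
There is only one conformal measure $\nu$. Hence $\nu_t\to\nu$.
\end{proposition}

\begin{proof}
We follow Sullivan's shadow argument \cite{Su}. Let $\nu,\nu'$ be conformal, and put $O_D(\gamma)=\{\xi\in\partial\Gamma:(e|\xi)_\gamma\leq D\}$.

For large $D$, the complement of $\gamma^{-1}O_D(\gamma)$ has uniformly small visual diameter. Since $\Gamma$ fixes no boundary point, $\nu$ is not a Dirac mass. So $\nu(\gamma^{-1}O_D(\gamma))\geq c$. On this set, $K(\gamma^{-1},\cdot)\asymp G_0(e,\gamma)$ by Proposition~\ref{Ancona}(a). Therefore, for every large $D$, with constants depending on $D$,
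$$\nu(O_D(\gamma))\asymp G_0(e,\gamma)^2\asymp\nu'(O_D(\gamma)).$$

Fix a large $D$. By (G3), every conical point lies in shadows $O_D(\gamma)$ of arbitrarily small diameter. By hyperbolicity, there is $D'$ with the following property: if $O_D(\gamma)$ meets $O_D(\gamma')$ and $d_X(e,\gamma)\leq d_X(e,\gamma')$, then $O_D(\gamma')\subset O_{D'}(\gamma)$.

Let $U\subset\partial\Gamma$ be open. Among the shadows contained in $U$, select disjoint ones $O_D(\gamma_j)$ greedily, in order of increasing $d_X(e,\gamma)$. The sets $O_{D'}(\gamma_j)$ cover the conical points of $U$, so
$$\nu(U)\leq\sum_j\nu(O_{D'}(\gamma_j))\leq C\sum_j\nu'(O_D(\gamma_j))\leq C\nu'(U).$$
Thus any two conformal measures are equivalent. If $\nu\neq\nu'$, the normalized positive and negative parts of $\nu-\nu'$ would be conformal and mutually singular, which is impossible.
\end{proof}

\begin{corollary}\label{ratios}
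If $\mu$ is divergent, then $G_t^2(e,v)/T_2(t)$ has a finite positive limit for each $v\in\Gamma$. So does $b_H(t)/T_2(t)$ for each amenable $H\in\HH$.
\end{corollary}

\begin{proof}
The first ratio is $\int K_t(v,\cdot)\,d\nu_t$, and $(*)$ applies. For the second, choose a continuous $\chi\geq0$ with compact support in $\Gb\setminus\{\xi_H\}$ such that $\sum_{h\in H}\chi(hy)=1$. Then $b/T_2=\int\chi\varphi_t^2\,d\nu_t$. By \eqref{average} and Proposition~\ref{Ancona} with $Z=H$, the integrand satisfies $(*)$. The limit is positive by Lemma~\ref{kappa}.
\end{proof}

\subsection{The contribution of a cusp}
Here $\mu$ may be convergent or divergent. For amenable $H$, put $b^v(t)=\sum_{y\in E}\psi_t(y)\psi_t(yv)$. By the Harnack inequality and \eqref{average}, $\psi_t(yv)\asymp\psi_t(y)$. So $b^v\asymp b\asymp T_2$.

\begin{proposition}\label{cusp}
Let $H\in\HH$ be amenable, and let $k\geq3$ satisfy $\tau(g_t^k)\to\infty$. Assume that $\mu$ is convergent or that $v=e$. Then
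$$Z_{H,k}^v(t)\sim b(t)^{k-1}b^v(t)\,\tau(g_t^k).$$
\end{proposition}

\begin{proof}
\emph{Step 1.} For $y,y'\in\Gamma$, let $g_t^{y,y'}(h)=G_t(y,hy')$. We show that
\begin{equation}\label{Schatten}
\|g_t^{y,y'}-\psi_0(y)\psi_0(y')g_t\|_k=o(\|g_t\|_k).
\end{equation}
Cut paths at their first and last visits to $H$. This gives $g_t^{y,y'}=f_{y,t}*g_t*f_{y',t}^*+r_t$, where $f^*(h)=f(h^{-1})$ and $r_t$ accounts for the paths that avoid $H$. Extending those paths by a translate of a fixed shortest path from $y'$ to $H$, we get $\|r_t\|_k\leq|r_t|_1\leq C_{y'}\psi_0(y)$.

Next, fix $h\in H$. The support of $q_{t_0}$ generates $H$, so
$$(\delta_h-\delta_e)^*(\delta_h-\delta_e)\leq C_h\Delta_{t_0}\leq C_hg_t^{-1}.$$
Thus $(\delta_h-\delta_e)g_t^{1/2}$ is bounded in operator norm, and
$$\|(\delta_h-\delta_e)g_t\|_k\leq C_h\|g_t^{1/2}\|_k\leq C_h\|g_t\|_k^{1/2}=o(\|g_t\|_k).$$
By taking adjoints, the same holds with $\delta_h-\delta_e$ on the right. Now $f_{y,t}\to f_{y,0}$ in $\ell^1$. Approximating $f_{y,0}$ and $f_{y',0}$ in $\ell^1$ by finitely supported functions proves \eqref{Schatten}.

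\emph{Step 2.} Fix $\mathbf y\in E^k$ and put $y_{k+1}=y_1v$. Let $S_t(\mathbf y)$ be the part of $Z^v_{H,k}(t)$ that comes from tuples $(h_1y_1,\dots,h_ky_k)$. Without the constraint $|h_i^{-1}h_j|>L_0$, this sum would be $\tau(g_t^{y_1,y_2}\cdots g_t^{y_k,y_{k+1}})$.

We have $g_t^{y_i,y_{i+1}}\leq C_{\mathbf y}g_t$ pointwise, and $g_t^{*j}(h)\leq\tau(g_t^j)$. So the terms violating the constraint add up to at most
$$C_{\mathbf y}\sum_{j=1}^{k-1}\tau(g_t^j)\tau(g_t^{k-j})\leq C_{\mathbf y}\,\tau(g_t^k)^{\frac{k-2}{k-1}}.$$
Here we used the log-convexity of $j\mapsto\tau(g_t^j)$ and the bound $\tau(g_t)\leq G_0(e,e)$. By \eqref{Schatten} and H\"older's inequality for $\tau$, it follows that
$$F_t(\mathbf y):=\frac{S_t(\mathbf y)/\tau(g_t^k)-\prod_{i=1}^k\psi_t(y_i)\psi_t(y_{i+1})}{\prod_{i=1}^kG_t(e,y_i)^2}\longrightarrow0.$$

\emph{Step 3.} By \eqref{factor} and Lemma~\ref{kappa}, $F_t$ is uniformly bounded on $E^k$. Since
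$$Z^v_{H,k}/\tau(g_t^k)-b^{k-1}b^v=T_2^k\int_{E^k}F_t\,d\nu_t^{\otimes k},$$
it remains to show that the integral tends to $0$. If $\mu$ is convergent, this is dominated convergence.

Suppose that $\mu$ is divergent and $v=e$. Apply Proposition~\ref{Ancona}(b) with $Z=\bigcup_{|h|>L_0}hE$. When $y_i\in E$ varies near a conical point, every term of $S_t(\mathbf y)/\prod_jG_t(e,y_j)^2$ changes by a factor uniformly close to $1$. The same is true of $\varphi_t(y_i)$, by \eqref{average}. So $F_t$ is equicontinuous along $E^k$.

Extend $F_t$ by $0$ outside $E^k$. Then $F_t(\mathbf y)\to0$ as $(t,\mathbf y)\to(0,\boldsymbol\xi)$, for every conical tuple $\boldsymbol\xi$. The continuous mapping theorem concludes the proof.
\end{proof}

\section{Local limit theorems}\label{secLLT}

\subsection{A Tauberian lemma}
The following is the argument of \cite[Section~9]{GL}.

\begin{lemma}\label{Tauber}
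Let $k\geq2$, let $\omega>0$ and let $\ell$ be slowly varying. Suppose that $G_t^k(e,v)\sim C_vt^{-\omega}\ell(1/t)$ with $C_v>0$, for every $v$. Then $\mu^{*n}(v)\sim cC_v\rho^nn^{\omega-k}\ell(n)$.
\end{lemma}

\begin{proof}
For some odd $n$, the operator $P^n-\mu^{*n}(e)$ has a non-negative kernel and $\mu^{*n}(e)>0$. Its norm is then $\rho^n-\mu^{*n}(e)$, so $-\rho$ is not in the spectrum of $P$.

Let $a_n$ be the $n$th moment of the restriction to $[0,1]$ of the spectral measure of $P/\rho$ at $\delta_e+\delta_v$. Then $a_n$ is non-increasing, and
$$2\rho^{-n}(\mu^{*n}(e)+\mu^{*n}(v))=a_n+O(e^{-cn}).$$
We have $G_t^k=\sum_n\binom{n+k-1}{k-1}(\rho+t)^{-n-k}P^n$. So Karamata's theorem \cite[Corollary~1.7.3]{BGT} gives $\sum_{n\leq N}n^{k-1}a_n\sim c(C_e+C_v)N^\omega\ell(N)$, with $c$ independent of $v$.

Compare this sum at $N$ and at $(1\pm\epsilon)N$. By monotonicity, we get $a_n\sim c\omega(C_e+C_v)n^{\omega-k}\ell(n)$. Subtracting half of this relation for $v=e$ gives the result.
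\end{proof}

\subsection{The spectrally positive recurrent case}
We prove Theorem~\ref{thmSPR} by showing that $T_3/T_2^3$ converges.

Let $\Omega\subset\Gb^3$ be the open set of triples in which no boundary point is repeated. The group $\Gamma$ acts properly on $\Omega$. Given $D$, choose a continuous $f:\Omega\to[0,1]$ with compact support, equal to $1$ on the triples that are pairwise $D$-separated by $e$. Put
$$\chi_D=\frac{f}{\max\big(1,\sum_\gamma f\circ\gamma\big)},\qquad\widetilde\chi_D=\sum_\gamma\chi_D\circ\gamma.$$
Then $0\leq\widetilde\chi_D\leq1$, and $\widetilde\chi_D=1$ on every triple that is pairwise $D$-separated by some point. Unfolding the sum gives
$$\frac1{T_2^3}\sum_{\Gamma\backslash\Gamma^3}\widetilde\chi_DW_t^e=\int\chi_D(x,y,z)\,\theta_t(x,y)\theta_t(y,z)\theta_t(z,x)\,d\nu_t^{\otimes3}.$$
By Proposition~\ref{Ancona}, the integrand satisfies $(*)$. By Proposition~\ref{unique}, the integral converges.

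By (G2), a triple with $\widetilde\chi_D<1$ has projections pairwise at distance $>L(D)$ on some coset, where $L(D)\to\infty$ as $D\to\infty$. By \eqref{factor}, for large $D$ these triples contribute at most
$$CT_2^3\sum_{H\in\HH}\ \sum_{\substack{h,h'\in H\\|h|>L(D)}}g_0(h)\,g_0(h^{-1}h')\,g_0(h').$$
The double sum tends to $0$ as $D\to\infty$, because $\tau(g_0^3)<\infty$. Hence $T_3/T_2^3$ has a finite limit, which is positive by Lemma~\ref{lower}.

Now $(T_2^{-2})'=4T_3/T_2^3$ and $T_2(0)=\infty$, so $T_2(t)\sim ct^{-1/2}$. Corollary~\ref{ratios} and Lemma~\ref{Tauber}, with $k=2$, finish the proof.\qed

\subsection{The divergent case}
We turn to Theorem~\ref{thmLLT}. The bound $d\geq5$ is in Lemma~\ref{traces}. Let $\mu$ be divergent. If $d\geq7$, then every $\tau(g_{H,t}^3)$ is bounded, and Theorem~\ref{thmSPR} applies.

Let $d\in\{5,6\}$, and put $Y(t)=T_1(0)-T_1(t)$, so that $Y'=T_2$. For a degenerate $H$, Lemma~\ref{kappa} and Corollary~\ref{ratios} give
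$$b_H\sim c_HT_2,\qquad\kappa_H\sim c_HY.$$
If $H$ is degenerate with $d_H=d$, then Lemma~\ref{traces} and Proposition~\ref{cusp} give $Z^e_{H,3}\sim cT_2^3\Lambda_{3,d}(Y)$. All other terms in Proposition~\ref{polygons} are of smaller order. We obtain the asymptotic differential equation
$$\Big(\frac1{Y'}\Big)'=\frac{2T_3}{T_2^2}\sim c\,Y'\Lambda_{3,d}(Y).$$
Since $Y$ and $1/Y'$ vanish at $0$, it integrates to $1/Y'\sim c\int_0^Y\Lambda_{3,d}(s)\,ds$. We solve this as in \cite{DPTex}.

If $d=5$, then $Y'Y^{1/2}\sim c$. So $Y\sim ct^{2/3}$ and $T_2\sim ct^{-1/3}$.

If $d=6$, then $Y'Y\log(1/Y)\sim c$, so $Y^2\log(1/Y)\sim ct$. Hence $\log(1/Y)\sim\frac12\log(1/t)$ and $Y\sim c(t/\log(1/t))^{1/2}$. This gives $T_2\sim c(t\log(1/t))^{-1/2}$.

Corollary~\ref{ratios} and Lemma~\ref{Tauber}, with $k=2$, now give the laws $n^{-5/3}$ and $n^{-3/2}\log(n)^{-1/2}$.

\subsection{The convergent case}
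Let $\mu$ be convergent. Then $T_2$ is bounded. For a degenerate $H$, the functions $b_H$ and $b_H^v$ have finite positive limits, and $\kappa_H(t)\sim b_H(0)t$.

By Lemma~\ref{traces}, Proposition~\ref{polygons} and induction, $T_j$ is bounded for $j<d/2$, and $T_j=O(\log(1/t))$ for $j=d/2$. If $d=\infty$, this shows that $\sum_nn^j\rho^{-n}\mu^{*n}(e)<\infty$ for all $j$. The last assertion of the theorem follows by the Harnack inequality.

If $d<\infty$, take $k=\lfloor d/2\rfloor+1\geq3$. The error term in Proposition~\ref{polygons} is $O(\log(1/t)^k)$. Each degenerate $H$ with $d_H=d$ contributes $\sim c_{H,v}t^{d/2-k}$ with $c_{H,v}>0$, by Lemma~\ref{traces} and Proposition~\ref{cusp}. The other subgroups contribute $o(t^{d/2-k})$. Lemma~\ref{Tauber}, with $\omega=k-d/2$, gives the law $n^{-d/2}$. This completes the proof of Theorem~\ref{thmLLT}.\qed

\section{Constructing convergent and critical random walks}\label{secconstruction}
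As in \cite{DPTex}, we find the critical measure by continuity along a segment of measures. No explicit formula is available here, so we first need estimates that are uniform along the segment.

\subsection{Uniform Ancona inequalities}
The proof below is the barrier argument of Gou\"ezel \cite{Go}, in the Floyd setting of \cite{GGPY,DG}. We include it because the uniformity in $\mu$ is essential.

\begin{proposition}\label{uniform}
Consider a family of symmetric admissible measures with the same finite support. Assume that their values on the support lie in a compact subset of $(0,\infty)$, and that $G_0(e,e)$ is bounded over the family. Then the constants in Proposition~\ref{Ancona}(a) can be chosen uniformly over the family.
\end{proposition}

\begin{proof}
All constants below are uniform. Let $B_n$ be the word ball of radius $n$. Let $\Fl$ be the Floyd metric, in which an edge at distance $j$ from $e$ has length $\lambda^j$. By \cite{Ge}, we can fix $\lambda<1$ such that the Floyd completion maps continuously to $\Gb$. Then distinct points that are $D$-separated by $e$ satisfy $\Fl(x,z)\geq c_D$.

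A word geodesic that avoids $B_j$ has Floyd length $O((j+1)\lambda^j)$. Hence:
\begin{equation}\label{Karlsson}
\text{if }\Fl(x,z)\geq w,\ w\leq1,\text{ every geodesic from $x$ to $z$ meets }B_{C\log(2/w)}.
\end{equation}

\emph{Step 1: the sums $M_j=\sum_{|x|=j}G_t(e,x)^2$ are bounded.} By compactness of $\Gb^2$, there are $D$ and a finite set $F$ such that, for all $x,y$, the point $e$ $D$-separates $x^{-1}$ and $\gamma y$ for some $\gamma\in F$. By \eqref{Karlsson}, every geodesic from $e$ to $x\gamma y$ passes near $x$. So for $|x|=|y|=j$, we have $|x\gamma y|=2j+O(1)$, and the map $(x,y)\mapsto x\gamma y$ has bounded multiplicity. By \eqref{supermult}, $M_j^2\leq C\sup_iM_i$. The supremum is finite for $t>0$, so it is at most $C$.

\emph{Step 2.} Let $G^{(n)}(x,z)$ be the contribution to $G_t(x,z)$ of the paths with no interior vertex in $B_n$. We claim that, for large $n$,
\begin{equation}\label{barrier}
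|x|,|z|\in\{n,n+1\}\text{ and }\Fl(x,z)\geq n^{-2}\quad\Longrightarrow\quad G^{(n)}(x,z)\leq e^{-cn^2}.
\end{equation}
Put $w=n^{-2}/(2n+1)$, and assume $\lambda^{n-1}\leq w/4$. For $1\leq i\leq n$, choose $s_i$ independently and uniformly in $[(2i-1)w,2iw]$. Set
$$A_i=\{y\notin B_n:\ 0\leq\Fl(x,y)-s_i\leq\lambda^{|y|-1}\}.$$
Every path counted in $G^{(n)}(x,z)$ meets $A_1,\dots,A_n$ in this order. The sets $A_i$ are at mutual Floyd distance at least $w/2$. A given $y$ lies in $A_i$ with probability at most $\lambda^{|y|-1}/w$.

By \eqref{Karlsson}, at most $(|v|+1)n^C$ pairs $(y,y')$ satisfy $y^{-1}y'=v$ and $\Fl(y,y')\geq w/2$. If $y,y'\notin B_n$, then $|y|+|y'|\geq n+|v|/2$. By Step 1,
$$\mathbb E\sum_{y\in A_i,\,y'\in A_{i+1}}G_t(y,y')^2\leq n^C\lambda^n\sum_v(|v|+1)\lambda^{|v|/2}G_t(e,v)^2\leq n^C\lambda^n.$$
By Step 1 and the Harnack inequality, $\sum_{y\in A_1}G_t(x,y)^2$ and $\sum_{y\in A_n}G_t(y,z)^2$ have expectation at most $C^n$.

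Choose the $s_i$ so that each of these $n+1$ sums is at most $n+2$ times its expectation. Cutting paths at the $A_i$ and using the Cauchy--Schwarz inequality gives $G^{(n)}(x,z)\leq C^n(n^C\lambda^n)^{(n-1)/2}$. This proves \eqref{barrier}.

\emph{Step 3.} Let $|x|=n+1\geq|z|$ and $\Fl(x,z)\geq n^{-2}$. Decompose both $G_t(x,z)$ and $G_t(x,e)$ according to the first point $x'$ at which the path enters $B_n$. By \eqref{barrier}, the paths to $z$ that miss $B_n$, or that have $\Fl(x,x')\geq n^{-2}$, contribute at most $C^ne^{-cn^2}$. Since $G_t(x,e)G_t(e,z)\geq C^{-n}$, we get
$$\theta_t(x,z)\leq\max\{\theta_t(x',z):|x'|=n,\ \Fl(x,x')<n^{-2}\}+C^ne^{-cn^2}.$$

Now let $\Fl(x,z)\geq\epsilon$, and choose a large $n_0$ with $\sum_{n\geq n_0}n^{-2}\leq\epsilon/4$. Apply the inequality repeatedly to whichever point is farther from $e$, until both lie in $B_{n_0}$. Each $n$ is used at most twice, so the Floyd distance stays at least $\epsilon/2$. Thus $\theta_t(x,z)\leq C^{n_0}+C$.
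\end{proof}

\subsection{Counting words}
Fix $H$ as in Theorem~\ref{thmconstruction}. The maximal finite normal subgroup $N$ of $\Gamma$ lies in every member of $\HH$. Lift a measure on $\Gamma/N$ uniformly along the fibres. Its convolution powers and first return kernels lift in the same way, so convergence and degeneracy are unchanged. We may therefore assume that $N$ is trivial.

By a theorem of Abbott and Dahmani \cite{AD}, there is then $a\neq e$ with $\langle H,a\rangle=H*\langle a\rangle$. Fix a finite symmetric set $S\subset\Gamma\setminus H$ that contains $a$ and generates $\Gamma$ together with $H$.

A \emph{word of length $n$} is a sequence $h_0s_1h_1\cdots s_nh_n$, with $h_i\in H$ and $s_i\in S$, such that the cosets $Q_i=h_0s_1\cdots s_iH$ $(1\leq i\leq n)$ and $Q_0=H$ are all distinct. An \emph{excursion of length $n$} is a sequence $s_1h_1\cdots h_{n-1}s_n$ whose product lies in $H$, and for which $Q_0,\dots,Q_{n-1}$ are distinct (with $h_0=e$). The next lemma is a counting version of Osin's bound on isolated components \cite{Os}.

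\begin{lemma}\label{count}
There is $C_0\geq1$ such that each of the following sets has at most $C_0^{n+1}$ elements:
\begin{enumerate}
\item[(a)] the words of length $n$ with a given product;
\item[(b)] the words of length $n$ with product in a given $H'\in\HH\setminus\{H\}$;
\item[(c)] the excursions of length $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coned-off Cayley graph, for a finite generating set containing $S$, is hyperbolic and fine \cite{Bo}. By hyperbolicity, a closed path of length $l$ is, as an integral chain, a sum of at most $Kl$ circuits of length at most $K$. By fineness, there is a finite symmetric set $F$ such that $x^{-1}x'\in F$ whenever such a circuit passes from $x$ to $x'$ through a cone vertex.

A word or an excursion defines a path of length $O(n+1)$. This path crosses the cone vertex of $Q_i$ from an entry point $x_i$ to the exit point $y_i=x_ih_i$. In cases (b) and (c), close it through the cone vertex of $H'$ or of $H$. In case (a), close it with the reverse of one fixed word of the set. Let $x_i',y_i'$ be the entry and exit points of that fixed word in $Q_i$, if it visits $Q_i$.

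Write the closed path as a sum of short circuits, and look at the edges at the cone vertex of $Q_i$. The formal sum $y_i-x_i$, or $y_i-x_i-y_i'+x_i'$, is then a sum of $l_i$ differences $x'-x$ with $x^{-1}x'\in F$. Moreover, $\sum_il_i\leq C(n+1)$.

Following these differences backwards from $y_i$, we reach $x_i$ or $y_i'$ in at most $l_i$ steps. So the word or excursion can be rebuilt from left to right from the letters $s_i$, the integers $l_i$, at most $n+1$ binary choices, and at most $C(n+1)$ elements of $F$. The number of such data is exponential in $n+1$.
\end{proof}

\subsection{A segment of measures}
Fix $u\in H$ of infinite order, and a finite symmetric generating set $S_H\ni e$ of $H$. Let $0<\beta\leq\alpha\leq1$. Let $\eta$ be the measure equal to $\alpha$ at $a^{\pm1}$ and to $\beta$ on the rest of $S$. Put
$$\sigma_\varepsilon=\delta_u+\delta_{u^{-1}}+\varepsilon\mathbf 1_{S_H},\qquad\mu_\varepsilon=\sigma_\varepsilon+\eta\quad(\beta\leq\varepsilon\leq1).$$
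Each $\mu_\varepsilon$ is symmetric, admissible and aperiodic. Below, $g_t$, $q_t$ and $\kappa$ refer to $H$, and $M=G_t(e,e)$. Note that $q_t\geq\sigma_\varepsilon$, so that $g_t^{-1}\geq\Delta^{\sigma_\varepsilon}$.

Cut a path at its last visit to $H$, then at its last visit to the coset it enters next, and so on. This gives
\begin{equation}\label{erasure}
G_t(e,x)\leq\sum_{\text{words with product }x}\ \prod_i\eta(s_i)\prod_ig_t(h_i).
\end{equation}
In the same way, $q_t(h)-\sigma_\varepsilon(h)$ is at most the corresponding sum over the excursions with product $h$.

\begin{lemma}\label{apriori}
If $\alpha$ is small, then $\alpha M\leq4\alpha^{1/5}$ and $\alpha\|g_t\|_2\leq2$, for all $\beta$, $\varepsilon$ and $t$.
\end{lemma}

\begin{proof}
We may assume $t>0$. Let $G^\circ$ be the Green function of the paths that never step from $x$ to $xa$. Cutting at the last such step gives
$$G_t(y,z)=G^\circ(y,z)+\alpha G_t(y,x)G^\circ(xa,z).$$
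Apply this with $y=xa$ and with $y=e$. We obtain
$$G_t(e,xax')\geq\frac{\alpha}{1+\alpha M}\,G_t(e,x)G_t(e,x').$$
The products $h_1ah_2\cdots ah_n$ with $h_i\in H\setminus\{e\}$ are distinct, and $T_2(t)$ is finite. Letting $n\to\infty$ forces $\alpha^2\sum_{h\neq e}g_t(h)^2\leq(1+\alpha M)^2$. Hence $\alpha\|g_t\|_2\leq1+2\alpha M$.

On the other hand, $g_t^{-1}\geq\Delta^{\sigma_0}$, which is the usual Laplacian of $\langle u\rangle\cong\Z$. So the spectral projection of $g_t^{-1}$ on $[0,s]$ has trace at most $s^{1/2}$. By the Cauchy--Schwarz inequality, $M=\tau(g_t)\leq s^{-1}+s^{1/4}\|g_t\|_2$. With $s=\alpha^{4/5}$, this gives $\alpha M\leq2\alpha^{1/5}(1+\alpha M)$. Both claims follow.
\end{proof}

Since $d_H\geq5$, the number $A=\lim_{s\to0}\|(s+\Delta^{\sigma_1})^{-1}\|_2$ is finite, as in the proof of Lemma~\ref{traces}. Fix $\alpha$ so small that Lemma~\ref{apriori} holds and
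$$C_0\alpha M\leq1/2,\qquad\alpha A\sqrt{C_0|S|}<1.$$

\begin{lemma}\label{endpoints}
No $\mu_\varepsilon$ is degenerate along any $H'\in\HH\setminus\{H\}$, and $|g_{H',0}|_1$ is bounded uniformly in $\varepsilon$. The measure $\mu_1$ is convergent. If $\beta$ is small, then $\mu_\beta$ is not degenerate along $H$.
\end{lemma}

\begin{proof}
By \eqref{erasure} and Lemma~\ref{count}(b),
$$|g_{H',0}|_1\leq\sum_nC_0^{n+1}\alpha^nM^{n+1}\leq1/\alpha.$$
By \eqref{firstreturn}, this forces $\|q_{H',0}\|\leq|q_{H',0}|_1<\rho$.

For $\varepsilon=1$, we have $\|g_t\|_2\leq A$. By \eqref{erasure}, Lemma~\ref{count}(a) and the Cauchy--Schwarz inequality,
$$T_2(t)^{1/2}\leq\sum_{n\geq0}C_0^{(n+1)/2}(|S|\alpha^2)^{n/2}A^{n+1}<\infty.$$

Finally, let $\varepsilon=\beta$. An excursion whose letters $s_i$ all equal $a^{\pm1}$ has product $e$, by the normal form in $H*\langle a\rangle$. By Lemma~\ref{count}(c), the other excursions contribute at most $\sum_{n\geq2}C_0^{n+1}\beta(\alpha M)^{n-1}\leq C_0^2\beta$. Therefore
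$$q_0=q_0(e)\delta_e+\sigma_0+q',\qquad q'\geq0,\qquad|q'|_1\leq(C_0^2+|S_H|)\beta.$$
If $\mu_\beta$ were degenerate along $H$, then $|q_0|_1=\rho$. Dropping $q'$ in \eqref{firstreturn} would give $g_0\geq(|q'|_1+\Delta^{\sigma_0})^{-1}$ pointwise. The $\ell^2$ norm of the right side tends to infinity as $\beta\to0$. For small $\beta$, this contradicts $\alpha\|g_0\|_2\leq2$.
\end{proof}

\subsection{The phase transition}
Fix a small $\beta$. Recall that a convergent measure is degenerate along some parabolic subgroup \cite[Proposition~5.8]{D1}. By Lemma~\ref{endpoints}, every convergent $\mu_\varepsilon$ is thus degenerate along $H$. In particular, $\mu_1$ is of the first kind in Theorem~\ref{thmconstruction}. The measure $\mu_\beta$ is of the third kind, and it is divergent.

We claim that $T_2(0)^{-2}$ and $\kappa(0)$ depend continuously on $\varepsilon\in[\beta,1]$. By Lemma~\ref{apriori}, Proposition~\ref{uniform} applies to this family. So the constants in Proposition~\ref{polygons}, in Lemma~\ref{lower} and in the bound $\kappa'\leq CT_2$ are uniform in $\varepsilon$.

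For $H'\neq H$, the traces $\tau(g_{H',t}^3)\leq|g_{H',0}|_1^3$ are uniformly bounded. For $H$, we have $g_t^{-1}\geq t+\Delta^{\sigma_\beta}$ and $d_H\geq5$. By the proof of Lemma~\ref{traces}, $\tau(g_t^3)\leq Ct^{-1/2}$. Hence
$$c\leq(T_2^{-2})'=4T_3/T_2^3\leq Ct^{-1/2}.$$
The lower bound gives $\kappa'\leq CT_2\leq Ct^{-1/2}$. Integrating, we get, uniformly in $\varepsilon$,
$$0\leq T_2(t)^{-2}-T_2(0)^{-2}\leq Ct^{1/2},\qquad0\leq\kappa(t)-\kappa(0)\leq Ct^{1/2}.$$

Now fix $t>0$. Both $\rho=\|P\|$ and $T_2(t)$ are continuous in $\varepsilon$. So is $\kappa(t)$, because $|q_t|_1=\sum_{n\geq1}(\rho+t)^{1-n}p_n(\varepsilon)$ for non-negative polynomials $p_n$ with $\rho^{1-n}p_n\leq|q_0|_1\leq\rho$, and this series converges uniformly. The claim follows.

Let $\varepsilon_*$ be the largest $\varepsilon$ at which $T_2(0)^{-2}=0$. It exists and lies in $[\beta,1)$. For $\varepsilon>\varepsilon_*$, the measure $\mu_\varepsilon$ is convergent, so $\kappa(0)=0$. By continuity, $\kappa(0)=0$ at $\varepsilon_*$ as well. Thus $\mu_{\varepsilon_*}$ is divergent and spectrally degenerate along $H$. Normalizing $\mu_1$, $\mu_{\varepsilon_*}$ and $\mu_\beta$ proves Theorem~\ref{thmconstruction}.\qed

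\end{document}
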